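\documentclass[12pt,oneside,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,a4wide,enumerate,url}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{teoA}{Theorem A}
\newtheorem*{teoB}{Theorem B}
\newtheorem*{teoC}{Theorem C}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem*{question}{Question}
\newtheorem*{claim*}{Claim}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\inv}{^{-1}}

\begin{document}

\title{Corners, grids, and a parity obstruction in finite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the counting form of the multidimensional Szemer\'edi theorem, and even that of the multidimensional van der Waerden theorem, is false for finite groups. There are finite metabelian groups $G$ of exponent $4$ and $2$-colourings of $G^3$ in which, for all but an arbitrarily small proportion of the elements $g$, no corner of side $g$ is monochromatic. The same mechanism produces dense subsets of Cartesian squares with a vanishing proportion of $3\times 2$-grids, as well as counterexamples among $p$-groups for every prime $p$. We deduce that multiple recurrence and the convergence of multiple ergodic averages both fail for three commuting actions of a countable amenable group.
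\end{abstract}

\maketitle

\section{Introduction}

Since the work of Furstenberg and Katznelson \cite{FK78}, it has been known that dense subsets of $\Z^d$ contain a homothetic copy of every finite configuration. Over finite groups, the natural form of this theorem is a counting statement. A \emph{(naive) corner of side $g$} in $G^d$ consists of the $d+1$ points
\[
(x_1,\ldots,x_d),\ (x_1g,x_2,\ldots,x_d),\ \ldots,\ (x_1,\ldots,x_{d-1},x_dg).
\]
If $G$ is abelian, then every subset of $G^d$ of density $\delta$ contains at least $\epsilon|G|^{d+1}$ corners, for some $\epsilon>0$ depending only on $\delta$ and $d$. This paper is concerned with whether such a statement holds in all finite groups.

The mere existence of a corner with $g\neq 1$ is not at issue, since large finite groups have large abelian subgroups \cite[Theorem A]{A16a}. The counting statement is also known for the triangular configurations of Bergelson, McCutcheon and Zhang \cite{BMZ97}, such as $(x,y)$, $(xg,y)$, $(xg,yg)$ (see \cite{S13} and Remark \ref{R:positive}). Naive corners have proved much less tractable. Austin \cite{A16a} counted them in $G^2$ for quasirandom $G$ and asked about arbitrary groups, a question which also appears as Problem 18 in Green's list \cite{Green}. Martin-Pizarro, Palac\'in and Wolf \cite{MPW} obtained a positive proportion of squares, and hence of corners, in every finite group, under the assumption that the subset of $G^2$ is almost surely stable. Under a further assumption on the group, they did the same for $3\times2$-grids.

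These results leave room for a general theorem, valid in all finite groups and all dimensions with no additional hypotheses. We show that there is no such theorem. The statement fails in dimension three, and it does so even for colourings with two colours (see Corollary \ref{C:corners}).

\begin{teoA}
For every $\epsilon>0$ there are a finite metabelian group $G$ of exponent $4$, a subgroup $N$ of index greater than $1/\epsilon$, and a red--blue colouring of $G^3$ with the following property.

For all $x,y,z$ in $G$ and all $g$ in $G\setminus N$, an odd number of the four points
\[
(x,y,z),\quad (xg,y,z),\quad (x,yg,z),\quad (x,y,zg)
\]
are red. In particular, some subset of $G^3$ of density at least $1/2$ contains fewer than $\epsilon|G|^4$ corners.
\end{teoA}

The construction applies to a large class of patterns (Corollary \ref{C:patterns}). It is not peculiar to the prime $2$: for every prime $p$, the counting statement fails for $p$-groups in dimension $p+1$ (Corollary \ref{C:odd}).

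The obstruction also reaches $2$-dimensional shapes. The $3\times2$-grids counted in \cite[Theorem 6.3]{MPW} in a subset $S$ of $G\times G$ are the elements of
\[
\Lambda_{3\times2}(S)=\left\{(x,y,h)\in G^3 :\
\begin{array}{l}(x,y),\ (xh,y),\ (hxh,y),\ (x,yh),\\ (xh,yh)\text{ and }(hxh,yh)\text{ all lie in }S\end{array}\right\}.
\]
In an abelian group, this set has positive density whenever $S$ does. In general, a dense set can avoid almost all copies of a triangle inside the grid (see Corollary \ref{C:grids}).

\begin{teoB}
For every $\epsilon>0$ there are a finite $2$-group $H$ and a subset $S$ of $H\times H$ of density at least $1/4$ such that the three points
\[
(xh,y),\quad (x,yh),\quad (hxh,yh)
\]
all lie in $S$ for fewer than $\epsilon|H|^3$ triples $(x,y,h)$. In particular, $|\Lambda_{3\times2}(S)|<\epsilon|H|^3$.
\end{teoB}

There is a parallel problem in ergodic theory. Given commuting measure-preserving actions $T_1,\ldots,T_d$ of a countable amenable group and a F\o lner sequence $(F_k)$, consider the averages
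\begin{equation}\label{E:averages}
\frac1{|F_k|}\sum_{g\in F_k}(f_1\circ T_1^g)\cdots(f_d\circ T_d^g).
\end{equation}
For the group $\Z$, these satisfy multiple recurrence \cite{FK78} and converge in norm \cite{T08}. Their behaviour for general amenable groups is raised at the end of \cite{A10}. If $T_i^g$ is replaced by $T_1^g\cdots T_i^g$, then both convergence \cite{ZK16} and recurrence \cite{A16b} hold for every amenable group, as conjectured in \cite{BMZ97}.

The closest negative results that we know of concern different situations. Bergelson and Hindman \cite{BH92} showed that the multidimensional IP van der Waerden theorem fails for a free group of infinite rank, which is not amenable (see the discussion in \cite[Section 6]{BR26}). The counterexamples of Bergelson and Leibman \cite{BL04} involve transformations which do not commute. Recently, Bergelson and Rodr\'iguez-Mart\'in \cite{BRM26} showed that averages of $\mu(A\cap (T^g)^nA)$ over an amenable group may diverge for $n\ge3$, but there the map $g\mapsto (T^g)^n$ is not an action. For the averages \eqref{E:averages} themselves, we prove the following (see Corollary \ref{C:ergodic}).

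\begin{teoC}
There is a countable, locally finite, metabelian group $\Gamma$ with the following properties.
\begin{enumerate}[(a)]
\item There are commuting measure-preserving actions $T_1,T_2,T_3$ of $\Gamma$ on a probability space and a set $A$ of measure $1/2$ such that
\[
A\cap T_1^gA\cap T_2^gA\cap T_3^gA=\emptyset
\]
for all $g$ outside a normal subgroup of infinite index, and hence for a set of $g$ of density $1$ along every F\o lner sequence.
\item For every F\o lner sequence in $\Gamma$, there are three commuting measure-preserving actions and a $\{\pm1\}$-valued function $f$ such that the averages \eqref{E:averages}, with $f_1=f_2=f_3=f$, converge neither weakly nor at any point.
\end{enumerate}
\end{teoC}

The proofs are elementary and rest on exact identities. We construct a group $G$ with a surjection $g\mapsto\bar g$ onto $V=(\Z/2\Z)^n$, and a function from $G^3$ to the group algebra $\F_2[V]$ whose sum over any corner of side $g$ equals $1+\bar g$. Applying linear functionals, we can express \emph{every} function $V\to\F_2$ vanishing at the identity as a sum over corners. In an abelian group, repeated differencing shows that only polynomials of degree at most $3$ arise in this way. The ingredients are classical: the Magnus embedding \cite{M39}, Fox derivatives \cite{F53}, and the splitting of an even symmetric form by means of an ordered basis. What we believe to be new is the way they combine around a triangle of coordinates.

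Two limitations should be stated. We do not settle Austin's question on corners in $G^2$; in fact, we prove that no identity of the above kind exists for corners or squares in dimension two (Proposition \ref{P:squares}). Moreover, the groups in Theorem B do not satisfy the condition on squaring imposed in \cite[Theorem 6.3]{MPW}. Thus Theorem B shows that the two hypotheses of that result cannot both be dropped, but does not decide whether stability alone can be.

\textbf{Outline of the paper.} Section \ref{S:patterns} fixes terminology and Section \ref{S:magnus} constructs the groups. Corners are treated in Section \ref{S:corners}, grids in Section \ref{S:grids} and odd primes in Section \ref{S:odd}. Theorem C is deduced in Section \ref{S:actions}. Section \ref{S:squares} explains why squares escape the construction.

\section{Patterns and colourings}\label{S:patterns}

Given a tuple $x$ in $G^d$, an element $g$ of $G$ and a subset $e$ of $\{1,\ldots,d\}$, we write $x\cdot g^e$ for the tuple obtained by multiplying the coordinates of $x$ indexed by $e$ on the right by $g$.

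\begin{definition}\label{D:pattern}
A \emph{pattern} in dimension $d$ is a non-empty family $\PP$ of subsets of $\{1,\ldots,d\}$. The points $x\cdot g^e$, with $e$ in $\PP$, form a \emph{copy of $\PP$ of side $g$}. For a subset $S$ of $G^d$, set
\[
\Lambda_\PP(S)=\{(x,g)\in G^d\times G :\ x\cdot g^e\in S\text{ for all }e\in\PP\}.
\]
The pattern $\PP$ is \emph{abundant} in a class of finite groups if for every $\delta>0$ there is some $\epsilon>0$ such that $|\Lambda_\PP(S)|\ge\epsilon|G|^{d+1}$ whenever $G$ lies in the class and $|S|\ge\delta|G|^d$.
\end{definition}

Inverting all coordinates shows that multiplying on the left would give the same notion.

\begin{example}
The \emph{star} in dimension $d$ is the pattern $\{\{1\},\ldots,\{d\}\}$. The \emph{corner} is the star together with the empty set. The \emph{cube} consists of all subsets, and for $d=2$ it is the \emph{square}.
\end{example}

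For comparison, we recall two standard positive results. They are not used in the proofs.

\begin{remark}\label{R:positive}~
\begin{enumerate}[(a)]
\item A pattern which is a chain under inclusion is abundant in the class of all finite groups. It is enough to consider the sets $e_k=\{k+1,\ldots,d\}$ for $0\le k\le d$. In the variables
\[
u_0=x_1\inv,\qquad u_i=x_ix_{i+1}\inv\quad(0<i<d),\qquad u_d=x_dg,
\]
the point $x\cdot g^{e_k}$ determines, and is determined by, the $u_j$ with $j\ne k$. Hence $\Lambda_\PP(S)$ is the set of simplices of a $(d+1)$-partite $d$-uniform hypergraph. The $|S|$ simplices with $g=1$ are edge-disjoint, so the removal lemma \cite{G07,NRS06,RS04} applies.
\item If all prime factors of $|G|$ exceed a suitable $K=K(\delta,d)$, then subsets of $G^d$ of density $\delta$ contain a positive proportion of cubes. This follows by the averaging argument of Varnavides \cite{V59}: apply the multidimensional Szemer\'edi theorem to the arrays $(x_1g^{k_1},\ldots,x_dg^{k_d})$ with $1\le k_i\le K$, and note that $g\mapsto g^j$ is a bijection for $1\le j\le K$. Any family of counterexamples must therefore involve small primes.
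\end{enumerate}
\end{remark}

The next lemma turns identities into colourings. Given a group $V$, we denote by $\lambda:\F_p[V]\to\F_p$ the linear map which extracts the coefficient of the identity element. Thus
\begin{equation}\label{E:lambda}
\lambda(v-1)=-1\qquad\text{for every }v\ne1\text{ in }V.
\end{equation}

\begin{lemma}\label{L:colouring}
Let $g\mapsto\bar g$ be a homomorphism from $G$ to $V$. Suppose that for each $g$ in $G$ we are given maps $\tau_1^g,\ldots,\tau_r^g$ from a set $Y$ to itself, all equal to the identity when $g=1$. If there are functions $\Phi_i:Y\to\F_p[V]$ with
\[
\sum_{i=1}^r\Phi_i(\tau_i^gy)=\bar g-1\qquad\text{for all }y\in Y\text{ and }g\in G,
\]
then $Y$ has a colouring with $p^{r-1}$ colours in which the points $\tau_1^gy,\ldots,\tau_r^gy$ never all have the same colour when $\bar g\ne1$.
\end{lemma}

\begin{proof}
Colour $y$ by the vector $(\lambda\Phi_1(y),\ldots,\lambda\Phi_r(y))$. By the case $g=1$ of the identity, its entries sum to $0$, so at most $p^{r-1}$ colours occur. If all the points $\tau_i^gy$ have colour $(c_1,\ldots,c_r)$, then $\lambda(\bar g-1)=c_1+\dots+c_r=0$. Hence $\bar g=1$ by \eqref{E:lambda}.
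\end{proof}

\section{Magnus groups and even forms}\label{S:magnus}

Fix a prime $p$, and let $n$ be a positive integer or $\infty$. The indices $a$ and $b$ range over the positive integers not exceeding $n$. Let $V$ be the elementary abelian $p$-group with basis $(v_a)$, written multiplicatively, and set
\[
R=\F_p[V],\qquad X_a=v_a-1.
\]
The ring $R$ is commutative and $X_a^p=0$. Let $M$ be the free $R$-module with basis $(\mathbf e_a)$. We write $u_a$ for the coordinates of an element $u$ of $M$, and define an $R$-linear map $\partial:M\to R$ by
\[
\partial u=\sum_aX_au_a .
\]

\begin{definition}\label{D:magnus}
Consider the semidirect product with underlying set $V\times M$ and multiplication
\[
(v,u)(v',u')=(vv',\,v'u+u').
\]
The \emph{Magnus group} $G_{p,n}$ is its subgroup generated by the elements $g_a=(v_a,\mathbf e_a)$. We write the elements of $G_{p,n}$ as $x=(\bar x,m(x))$.
\end{definition}

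The coordinates of $m(x)$ are Fox derivatives of a word representing $x$, but we need only the following facts.

\begin{lemma}\label{L:magnus}~
\begin{enumerate}[(a)]
\item The map $x\mapsto\bar x$ is a surjective homomorphism from $G_{p,n}$ to $V$, with elementary abelian kernel $N$. The group $G_{p,n}$ is metabelian of exponent $p^2$. It is finite if $n$ is finite, and countable and locally finite if $n=\infty$.
\item For all $x$ and $g$ in $G_{p,n}$, we have
\[
m(xg)=\bar g\,m(x)+m(g)\qquad\text{and}\qquad\partial m(x)=\bar x-1 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The kernel embeds in the additive group of $M$, so the exponent divides $p^2$. Equality holds because $m(g_a^p)=(1+v_a+\dots+v_a^{p-1})\mathbf e_a\neq0$. For finite $n$ both $V$ and $M$ are finite, and $G_{p,\infty}$ is the increasing union of the groups $G_{p,n}$. This gives (a).

The first formula in (b) is the definition of the product. The second holds for the generators, and it passes to products since $\bar g(\bar x-1)+(\bar g-1)=\bar x\bar g-1$. As the generators have finite order, every element is a product of generators.
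\end{proof}

\noindent\textbf{Until the end of Section \ref{S:grids}, we take $p=2$ and write $G$ for $G_{2,n}$.} In particular, signs play no role, $X_a^2=0$, and every $v$ in $V$ satisfies $v\inv=v$ and $v(1+v)=1+v$.

\medskip

The symmetric form $(u,u')\mapsto\partial u\,\partial u'$ vanishes on the pairs $(\mathbf e_a,\mathbf e_a)$. It can therefore be written as the sum of a bilinear form and its transpose.

\begin{definition}\label{D:beta}
Let $B:M\times M\to R$ be the $R$-bilinear form
\[
B(u,u')=\sum_{a<b}X_aX_b\,u_au'_b+\sum_aX_a\,u_au'_a ,
\]
and define $\beta:G\times G\to R$ by $\beta(x,y)=B(m(x),m(y))$.
\end{definition}

The second sum is a normalisation, which is only needed for part (d) below.

\begin{lemma}\label{L:beta}
The following identities hold for all $x$, $y$ and $g$ in $G$.
\begin{enumerate}[(a)]
\item $\beta(xg,y)=\bar g\,\beta(x,y)+\beta(g,y)$ and $\beta(x,yg)=\bar g\,\beta(x,y)+\beta(x,g)$.
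\item $\beta(x,y)+\beta(y,x)=(1+\bar x)(1+\bar y)$.
\item $\beta(x\inv,y)=\bar x\,\beta(x,y)$ and $\beta(y,x\inv)=\bar x\,\beta(y,x)$.
\item $\beta(x,x)=1+\bar x$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from Lemma \ref{L:magnus} (b) and bilinearity. For (b), the diagonal terms cancel and $X_a^2=0$, so
\[
B(u,u')+B(u',u)=\sum_{a\ne b}X_aX_b\,u_au'_b=\partial u\,\partial u'.
\]
Now use that $\partial m(x)=1+\bar x$. For (c), the equation $0=m(xx\inv)=\bar x\,m(x)+m(x\inv)$ gives $m(x\inv)=\bar x\,m(x)$.

Finally, (d) holds for the generators, as $\beta(g_a,g_a)=X_a$. If it holds for $x$ and for $y$, then by bilinearity and (b)
\begin{align*}
\beta(xy,xy)&=\bar y^2\beta(x,x)+\beta(y,y)+\bar y\,\big(\beta(x,y)+\beta(y,x)\big)\\
&=(1+\bar x)+(1+\bar y)+(1+\bar x)(1+\bar y)=1+\bar x\bar y .
\end{align*}
Hence it holds throughout $G$.
\end{proof}

Adding the two identities in (a) eliminates $\beta(x,y)$ and separates the variables $x$ and $y$:
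\begin{equation}\label{E:cross}
\beta(xg,y)+\beta(x,yg)=\beta(x,g)+\beta(g,y).
\end{equation}

\section{Corners in dimension three}\label{S:corners}

On the right-hand side of \eqref{E:cross}, the variable $x$ occurs in the first argument of $\beta$ and the variable $y$ in the second. If we sum around a cycle of coordinates, then each variable occurs once in each argument, and Lemma \ref{L:beta} (b) applies. After a correction, every coordinate contributes $1+\bar g$, so the sum is non-trivial when the cycle has odd length.

\begin{theorem}\label{T:main}
Set $\kappa(x,y)=\beta(x,y)+\bar x$ and $D_g(x,y)=\kappa(xg,y)+\kappa(x,yg)$. Then for all $x$, $y$, $z$ and $g$ in $G$,
\begin{equation}\label{E:triangle}
D_g(x,y)+D_g(y,z)+D_g(z,x)=1+\bar g .
\end{equation}
Consequently, the function $\Phi(x,y,z)=\kappa(x,y)+\kappa(y,z)+\kappa(z,x)$ satisfies
\begin{equation}\label{E:main}
\Phi(x,y,z)+\Phi(xg,y,z)+\Phi(x,yg,z)+\Phi(x,y,zg)=1+\bar g .
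\end{equation}
\end{theorem}

\begin{proof}
By \eqref{E:cross}, we have
\[
D_g(x,y)=\beta(x,g)+\beta(g,y)+\bar x(1+\bar g).
\]
The left-hand side of \eqref{E:triangle} is therefore the sum, as $s$ runs through $x$, $y$ and $z$, of
\[
\beta(s,g)+\beta(g,s)+\bar s(1+\bar g).
\]
By Lemma \ref{L:beta} (b), this expression equals $(1+\bar s)(1+\bar g)+\bar s(1+\bar g)=1+\bar g$. Three copies of $1+\bar g$ sum to $1+\bar g$, which proves \eqref{E:triangle}.

The first summand of $\Phi$ contributes
\[
\kappa(x,y)+\kappa(xg,y)+\kappa(x,yg)+\kappa(x,y)=D_g(x,y)
\]
to the left-hand side of \eqref{E:main}. In the same way, the other two summands contribute $D_g(y,z)$ and $D_g(z,x)$. Thus \eqref{E:main} follows from \eqref{E:triangle}.
\end{proof}

Theorem A is the following corollary, applied with $2^n>1/\epsilon$.

\begin{cor}\label{C:corners}
There is a red--blue colouring of $G^3$ in which every corner with side outside $N$ has an odd number of red points. If $n$ is finite, then some subset of $G^3$ of density at least $1/2$ contains at most $2^{-n}|G|^4$ corners.
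\end{cor}

\begin{proof}
Colour a point red if $\lambda\Phi$ takes the value $1$ there, and blue otherwise. The first assertion follows from \eqref{E:main} and \eqref{E:lambda}. Every corner contained in the larger colour class has $0$ or $4$ red points, so its side lies in $N$, which has index $2^n$.
\end{proof}

\begin{remark}~
\begin{enumerate}[(a)]
\item Take $n=\infty$. No non-empty product of distinct generators $g_a$ lies in $N$, so none is the side of a monochromatic corner. Hence the multidimensional IP van der Waerden theorem, stated for naive corners, fails in an amenable group. This has no bearing on its versions for triangular configurations.
\item In the language of \cite{MPW}, an ultraproduct of the groups $G_{2,n}$ is a non-standard finite group whose third power has an internal subset of Loeb measure at least $1/2$ in which all corners have their side in an internal subgroup of measure $0$.
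\end{enumerate}
\end{remark}

Identity \eqref{E:triangle} involves the coordinates only two at a time, so it applies to many other patterns.

\begin{definition}
Two coordinates $i$ and $j$ \emph{cross} in a pattern $\PP$ if some member of $\PP$ contains $i$ but not $j$, and some member contains $j$ but not $i$.
\end{definition}

\begin{cor}\label{C:patterns}
If a pattern $\PP$ in dimension $d$ has three pairwise crossing coordinates, then $G^d$ has a colouring with $8$ colours in which every monochromatic copy of $\PP$ has its side in $N$. In particular, for $d\ge3$, none of the star, the corner and the cube is abundant in the class of finite metabelian groups of exponent $4$.
\end{cor}

\begin{proof}
We may assume that the three coordinates are $1$, $2$ and $3$. Colour $x$ by
\[
\big(\lambda\kappa(x_1,x_2),\ \lambda\kappa(x_2,x_3),\ \lambda\kappa(x_3,x_1)\big),
\]
and suppose that the copy of $\PP$ given by $x$ and $g$ is monochromatic. Since $1$ and $2$ cross, this copy contains a point beginning with $(x_1g,x_2)$ and a point beginning with $(x_1,x_2g)$. Their colours agree, so $\lambda D_g(x_1,x_2)=0$. The same holds for the other two pairs, and \eqref{E:triangle} yields $\lambda(1+\bar g)=0$. Hence $g$ lies in $N$. For the last assertion, take the largest colour class and let $n$ grow.
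\end{proof}

A pattern has no two crossing coordinates exactly when it is a chain, and it is then abundant by Remark \ref{R:positive} (a). The only patterns left undecided for the class of all finite groups are those with a crossing pair but no three pairwise crossing coordinates.

\section{Triangles and grids}\label{S:grids}

In dimension two there is no triangle of coordinates. However, a $3\times2$-grid moves the first coordinate by both left and right multiplication, so we may use $x$, $x\inv$ and $y$ in place of $x$, $y$ and $z$. What is missing is an analogue of \eqref{E:cross} for the pair $x$, $x\inv$. We obtain one by passing to a central extension, in the spirit of the $3\times3$ matrix groups used for centre-by-metabelian groups in \cite{Gu73}.

\begin{lemma}\label{L:extension}
The set $H=G\times R$ is a group under the multiplication
\[
(x,r)(y,s)=\big(xy,\ r+s+\bar y\,\beta(x,y)\big).
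\]
It is a finite $2$-group if $n$ is finite.
\end{lemma}

\begin{proof}
The function $c(x,y)=\bar y\,\beta(x,y)$ vanishes if $x=1$ or $y=1$. By Lemma \ref{L:beta} (a) and the equation $\bar z^2=1$, both $c(x,y)+c(xy,z)$ and $c(y,z)+c(x,yz)$ are equal to
\[
\bar y\,\beta(x,y)+\bar y\bar z\,\beta(x,z)+\bar z\,\beta(y,z).
\]
So $c$ is a normalised $2$-cocycle, and $H$ is the corresponding central extension of $G$ by the additive group of $R$.
\end{proof}

We pull back $x\mapsto\bar x$ and $\beta$ along the projection $H\to G$, keeping the same notation. Lemma \ref{L:beta} and \eqref{E:cross} remain valid in $H$. Writing $w(x)$ for the second coordinate of an element $x$ of $H$, we have
\begin{equation}\label{E:w}
w(xy)=w(x)+w(y)+\bar y\,\beta(x,y).
\end{equation}

\begin{theorem}\label{T:grid}
There are functions $\Psi_1,\Psi_2,\Psi_3:H\times H\to R$ such that, for all $x$, $y$ and $g$ in $H$,
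\[
\Psi_1(xg,y)+\Psi_2(g\inv x,y)+\Psi_3(x,yg)=1+\bar g .
\]
\end{theorem}

\begin{proof}
Set $\sigma(x)=\bar x\,w(x)$.

\begin{claim*}
For all $x$ and $g$ in $H$, we have
\[
\sigma(xg)+\sigma(g\inv x)=\beta(x\inv,g)+\beta(g,x)+\bar x(1+\bar g).
\]
\end{claim*}

\begin{proof}[Proof of Claim]
Applying \eqref{E:w} to the product $gg\inv$ and using Lemma \ref{L:beta} (c) and (d), we get
\[
w(g)+w(g\inv)=\bar g\,\beta(g,g\inv)=\beta(g,g)=1+\bar g .
\]
Two more applications of \eqref{E:w} now give
\begin{align*}
w(xg)+w(g\inv x)&=1+\bar g+\bar g\,\beta(x,g)+\bar x\,\beta(g\inv,x)\\
&=1+\bar g+\bar g\,\beta(x,g)+\bar x\bar g\,\beta(g,x).
\end{align*}
The elements $xg$ and $g\inv x$ have the same image $\bar x\bar g$ in $V$. Multiplying by it, we obtain
\[
\sigma(xg)+\sigma(g\inv x)=\bar x(1+\bar g)+\bar x\,\beta(x,g)+\beta(g,x),
\]
and $\bar x\,\beta(x,g)=\beta(x\inv,g)$ by Lemma \ref{L:beta} (c).
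\end{proof}

Define
\begin{align*}
\Psi_1(x,y)&=\beta(x,y)+\sigma(x),\\
\Psi_2(x,y)&=\beta(x\inv,y)+\sigma(x),\\
\Psi_3(x,y)&=\beta(x,y)+\beta(x\inv,y).
\end{align*}
Since $(g\inv x)\inv=x\inv g$, the sum in the statement is the sum of the left-hand sides of the following three identities, which come from \eqref{E:cross} and the Claim:
\begin{align*}
\beta(xg,y)+\beta(x,yg)&=\beta(x,g)+\beta(g,y),\\
\beta(x\inv g,y)+\beta(x\inv,yg)&=\beta(x\inv,g)+\beta(g,y),\\
\sigma(xg)+\sigma(g\inv x)&=\beta(x\inv,g)+\beta(g,x)+\bar x(1+\bar g).
\end{align*}
The right-hand sides add up to $\beta(x,g)+\beta(g,x)+\bar x(1+\bar g)$, which equals $1+\bar g$ by Lemma \ref{L:beta} (b).
\end{proof}

Taking $2^n>1/\epsilon$ in the next corollary proves Theorem B.

\begin{cor}\label{C:grids}
There is a colouring of $H\times H$ with $4$ colours in which the points $(x,yh)$, $(hxh,yh)$ and $(xh,y)$ never all have the same colour when $\bar h\ne1$. If $n$ is finite, then some subset $S$ of $H\times H$ of density at least $1/4$ contains these three points for at most $2^{-n}|H|^3$ triples $(x,y,h)$.
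\end{cor}

\begin{proof}
By Theorem \ref{T:grid} and Lemma \ref{L:colouring}, there is a colouring with $4$ colours in which $(x'g,y')$, $(g\inv x',y')$ and $(x',y'g)$ never all have the same colour when $\bar g\ne1$. For $x'=xh$, $y'=yh$ and $g=h\inv$, these are the three points in the statement. Let $S$ be the largest colour class, and note that a proportion $2^{-n}$ of the elements $h$ satisfy $\bar h=1$.
\end{proof}

\section{Groups of odd order}\label{S:odd}

We return to an arbitrary prime $p$, and set $G=G_{p,n}$ and $d=p+1$. The bilinear form of Section \ref{S:magnus} is now replaced by a form in $p$ variables.

\begin{lemma}\label{L:multilinear}
There is an $R$-multilinear map $B_p:M^p\to R$ such that
\[
\sum_{\pi\in \mathrm{Sym}(p)}B_p\big(u^{\pi(1)},\ldots,u^{\pi(p)}\big)=\partial u^1\cdots\partial u^p
\]
for all $u^1,\ldots,u^p$ in $M$.
\end{lemma}

\begin{proof}
For a non-constant tuple of indices $\mathbf a=(a_1,\ldots,a_p)$, let $s(\mathbf a)$ be the order of its stabiliser in $\mathrm{Sym}(p)$. This is a product of factorials of integers less than $p$, so it is invertible in $\F_p$. Set
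\[
B_p(u^1,\ldots,u^p)=\sum_{\substack{a_1\le\dots\le a_p\\ a_1\ne a_p}}s(\mathbf a)\inv\prod_{j=1}^pX_{a_j}u^j_{a_j}.
\]
Summing over $\mathrm{Sym}(p)$ produces the term $\prod_jX_{b_j}u^j_{b_j}$ with coefficient $1$ for every non-constant tuple $(b_1,\ldots,b_p)$. The terms of $\partial u^1\cdots\partial u^p$ corresponding to constant tuples vanish, because $X_b^p=0$.
\end{proof}

\begin{theorem}\label{T:odd}
There are functions $\Phi_1,\ldots,\Phi_d:G^d\to R$ such that, for all $x$ in $G^d$ and $g$ in $G$,
\[
\sum_{i=1}^d\Phi_i\big(x\cdot g^{\{i\}}\big)=\bar g-1 .
\]
\end{theorem}

\begin{proof}
Call an $R$-valued function of $(x,g)$ a \emph{star sum} if it has the form $\sum_i\Phi_i(x\cdot g^{\{i\}})$ for some functions $\Phi_i$. Star sums form an $\F_p$-vector space, and we write $\equiv$ for congruence modulo this space. Our aim is to show that $\bar g-1\equiv0$.

By a \emph{word} we mean a sequence $\mathbf i=(i_1,\ldots,i_p)$ of distinct elements of $\{0,1,\ldots,d\}$. With the convention $x_0=g$, put
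\[
Q_{\mathbf i}=B_p\big(m(x_{i_1}),\ldots,m(x_{i_p})\big).
\]

\begin{claim*}
The functions $Q_{\mathbf i}$, for words $\mathbf i$ containing $0$, are all congruent to one another.
\end{claim*}

\begin{proof}[Proof of Claim]
Let $\mathbf i$ be a word not containing $0$, so that $Q_{\mathbf i}$ is a function of $x$ alone. Let $\mathbf i[s]$ be the word obtained by replacing its $s$th letter with $0$. By Lemma \ref{L:magnus} (b) and multilinearity,
\[
Q_{\mathbf i}\big(x\cdot g^{\{i_s\}}\big)=\bar g\,Q_{\mathbf i}(x)+Q_{\mathbf i[s]}(x,g).
\]
The left-hand side is a star sum. Hence the class of $Q_{\mathbf i[s]}$ does not depend on $s$, and we denote it by $[\mathbf i]$. If two words $\mathbf i$ and $\mathbf j$ not containing $0$ differ only in position $s$, then $\mathbf i[s]=\mathbf j[s]$, so $[\mathbf i]=[\mathbf j]$.

Since $d=p+1$, appending the missing letter identifies the words not containing $0$ with the orderings of $\{1,\ldots,d\}$. Changing the letter in position $s$ amounts to exchanging positions $s$ and $d$. These transpositions generate $\mathrm{Sym}(d)$, so all the classes $[\mathbf i]$ coincide. Finally, every word containing $0$ is of the form $\mathbf i[s]$.
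\end{proof}

Sum $Q_{\mathbf i}$ over the $p!$ orderings of $\{0,1,\ldots,p-1\}$. By the Claim, the result is congruent to $p!$ times a single function, and hence to $0$. By Lemmas \ref{L:multilinear} and \ref{L:magnus} (b), this says that
\[
(\bar g-1)\prod_{i=1}^{p-1}(\bar x_i-1)\equiv0 .
\]
Expand the product over $i$. For a non-empty subset $J$ of $\{1,\ldots,p-1\}$, write $\bar x_J=\prod_{j\in J}\bar x_j$. Then $\bar g\,\bar x_J$ is a function of $x\cdot g^{\{j\}}$ for any $j$ in $J$, and $\bar x_J$ is a function of $x\cdot g^{\{d\}}$. Thus $(\bar g-1)\bar x_J\equiv0$. The only remaining term is $(-1)^{p-1}(\bar g-1)$, which is therefore a star sum.
\end{proof}

Lemma \ref{L:colouring} now gives the following.

\begin{cor}\label{C:odd}
There is a colouring of $G^{p+1}$ with $p^p$ colours in which every monochromatic star has its side in $N$. In particular, neither the star nor the corner in dimension $p+1$ is abundant in the class of finite metabelian groups of exponent $p^2$. \qed
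\end{cor}

\section{Commuting actions of amenable groups}\label{S:actions}

Let $\Gamma=G_{2,\infty}$. This group is locally finite, hence amenable, and $V=\Gamma/N$ is infinite. So far we have only applied the functional $\lambda$ to \eqref{E:main}. By varying the functional, we can prescribe a triple correlation freely on $V\setminus\{1\}$. The systems below are subshifts defined by linear equations, of the kind introduced by Ledrappier \cite{L78}.

\begin{theorem}\label{T:universal}
Let $E$ be an arbitrary subset of $V\setminus\{1\}$. There are commuting actions $T_1,T_2,T_3$ of $\Gamma$ by homeomorphisms of a compact metrisable space $\Omega$, a Borel probability measure $\mu$ invariant under all three, and a continuous function $f:\Omega\to\{\pm1\}$ of mean $0$ such that
\[
(f\circ T_1^g)(f\circ T_2^g)(f\circ T_3^g)=
\begin{cases}-f&\text{if }\bar g\in E,\\ \phantom{-}f&\text{if }\bar g\notin E.\end{cases}
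\]
\end{theorem}

\begin{proof}
Let $\Omega$ be the set of all functions $\omega:\Gamma^3\to\F_2$ satisfying
\begin{equation}\label{E:subshift}
\omega(x,y,z)+\omega(xg,y,z)+\omega(x,yg,z)+\omega(x,y,zg)=1_E(\bar g)
\end{equation}
for all $x$, $y$, $z$ and $g$ in $\Gamma$. Extend the indicator function $1_E$ to a linear map $\lambda_E:R\to\F_2$. Since $1\notin E$, we have $\lambda_E(1+\bar g)=1_E(\bar g)$. By Theorem \ref{T:main}, the function $\lambda_E\circ\Phi$ belongs to $\Omega$.

Being non-empty, $\Omega$ is a coset of the compact group $\Omega_0\leqslant\F_2^{\Gamma^3}$ of solutions to the homogeneous equations. Let $\mu$ be the unique probability measure on $\Omega$ which is invariant under translation by $\Omega_0$.

The group $\Gamma^3$ acts on $\F_2^{\Gamma^3}$ by the automorphisms $(T^\gamma\omega)(q)=\omega(\gamma\inv q)$. Left multiplication maps corners to corners of the same side, so this action preserves $\Omega$ and $\Omega_0$. By uniqueness it also preserves $\mu$. Let $T_1$, $T_2$ and $T_3$ be its restrictions to the three factors of $\Gamma^3$, and set
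\[
f(\omega)=(-1)^{\omega(1,1,1)}.
\]
The constant function $1$ lies in $\Omega_0$, and adding it changes the sign of $f$. Hence $f$ has mean $0$. Finally, apply \eqref{E:subshift} with $x=y=z=1$ and with $g\inv$ in place of $g$. As $g$ and $g\inv$ have the same image in $V$, we obtain
\[
f(\omega)\,f(T_1^g\omega)\,f(T_2^g\omega)\,f(T_3^g\omega)=(-1)^{1_E(\bar g)},
\]
which is the required identity.
\end{proof}

\begin{cor}\label{C:ergodic}
The group $\Gamma$ has properties (a) and (b) of Theorem C, for both left and right F\o lner sequences.
\end{cor}

\begin{proof}
Let $(F_k)$ be a F\o lner sequence. The cosets of $N$ are left and right translates of one another, so the proportions of $F_k$ lying in any two given cosets differ by $o(1)$. There are infinitely many cosets, so each has density $0$ along $(F_k)$.

For (a), apply Theorem \ref{T:universal} with $E=V\setminus\{1\}$, and let $A=\{f=1\}$, which has measure $1/2$. If $\omega$ lies in $A\cap T_1^gA\cap T_2^gA\cap T_3^gA$, then $f$ equals $1$ at $\omega$ and at the three points $T_i^{g\inv}\omega$. This forces $\bar g=1$.

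For (b), write $\bar F_k$ for the image of $F_k$ in $V$. Choose $k_1<k_2<\cdots$ recursively so that a proportion less than $1/j$ of the elements of $F_{k_j}$ have their image in the finite set
\[
W_j=\{1\}\cup\bar F_{k_1}\cup\dots\cup\bar F_{k_{j-1}}.
\]
The sets $\bar F_{k_j}\setminus W_j$ are pairwise disjoint and do not contain $1$. Let $E$ be the union of those with $j$ odd, and apply Theorem \ref{T:universal}. The average \eqref{E:averages} equals $c_kf$, where
\[
c_k=\frac1{|F_k|}\sum_{g\in F_k}(-1)^{1_E(\bar g)}.
\]
By construction $|c_{k_j}-(-1)^j|\le2/j$. Thus the averages converge uniformly to $f$ along one subsequence and to $-f$ along another.
\end{proof}

\section{Squares}\label{S:squares}

It is natural to ask whether a more elaborate identity could also rule out corners or squares in $G^2$. The next result shows that it cannot. Corners correspond to the case $\phi_3=0$.

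\begin{prop}\label{P:squares}
Let $G$ be a finite group and let $Z$ be an abelian group. Suppose that $\phi_0,\ldots,\phi_3:G^2\to Z$ and $\psi:G\to Z$ satisfy
\[
\phi_0(x,y)+\phi_1(xg,y)+\phi_2(x,yg)+\phi_3(xg,yg)=\psi(g)
\]
for all $x$, $y$ and $g$ in $G$. If $\psi$ is constant on a set of density greater than $35/36$, then it is constant on $G$.
\end{prop}

\begin{proof}
We begin with the case of two points.

\begin{claim*}
Suppose that $\alpha(xg,y)+\alpha'(x,yg)=\theta(g)$ for all $x$, $y$ and $g$. If $\theta$ vanishes on a set of density greater than $8/9$, then $\theta(1)=0$.
\end{claim*}

\begin{proof}[Proof of Claim]
Write $\hat h=(h\inv,h)\in G^2$. For every $q$ in $G^2$, we have
\[
\alpha(q)+\alpha'(q\hat h)=\theta(h)\qquad\text{and}\qquad\alpha'(q)+\alpha(q\hat h)=\theta(h\inv).
\]
Suppose that $\hat h_1\cdots\hat h_9=1$, and that $\theta$ vanishes at $h_j$ for odd $j$ and at $h_j\inv$ for even $j$. Using the two equations alternately gives $\alpha(q)=-\alpha'(q)$, that is, $\theta(1)=0$.

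To find such elements, note that the triple $h_1=a$, $h_2=b$, $h_3=(ab)\inv$ satisfies $\hat h_1\hat h_2\hat h_3=([a,b],1)$, where $[a,b]=a\inv b\inv ab$. Writing $a^c=c\inv ac$, we have the commutator identity
\[
[a,c]\,[a^c,b^c]\,[bc,a]=1 .
\]
Hence the triples associated with the pairs $(a,c)$, $(a^c,b^c)$ and $(bc,a)$ concatenate to a sequence with $\hat h_1\cdots\hat h_9=1$. If $a$, $b$ and $c$ are independent and uniformly distributed, then each of these pairs is uniform on $G^2$, so each $h_j$ is uniform on $G$. By the union bound, some choice satisfies all nine vanishing conditions.
\end{proof}

Fix $u$ and $v$ in $G$. Subtracting the given identity at $g$ from the one at $gu$, we find functions $\alpha_i$ with
\[
\alpha_1(xg,y)+\alpha_2(x,yg)+\alpha_3(xg,yg)=\psi(gu)-\psi(g).
\]
Substituting $(xg,yg,g\inv)$ for $(x,y,g)$ turns this into
\[
\alpha_1(x,yg)+\alpha_2(xg,y)+\alpha_3(x,y)=\psi(g\inv u)-\psi(g\inv).
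\]
Now subtract this identity at $g$ from the one at $gv\inv$. The term $\alpha_3$ disappears, leaving an identity as in the Claim with
\[
\theta(g)=\psi(vg\inv u)-\psi(vg\inv)-\psi(g\inv u)+\psi(g\inv).
\]
This function vanishes outside a set of density less than $4/36=1/9$, so $\theta(1)=0$. As $u$ and $v$ were arbitrary, $\psi-\psi(1)$ is a homomorphism. One of its fibres has density greater than $1/2$, so it is trivial.
\end{proof}

Proposition \ref{P:squares} does not show that squares are abundant, but it does show that a counterexample in dimension two would need a different mechanism. Besides Austin's question, the following remain unanswered here.

\begin{question}
Are corners in dimension three, or $3\times2$-grids, abundant in the class of finite groups of odd order? Can the group in Theorem C be chosen finitely generated?
\end{question}

\end{document}
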